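\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{\LARGE\bf Emergence of chaos near the boundary\\ of algebraic billiard tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study almost tangential trajectories in a convex billiard table bounded by an algebraic curve other than an ellipse. We prove that the billiard map has positive topological entropy, arbitrarily close to the boundary, under an explicit condition on the complex inflection points and cusps of the curve. For a nonsingular curve the condition says only that no inflectional tangent is isotropic. In each degree it holds outside a proper algebraic set of curves, and no closeness to an integrable table is assumed. The proof shows that the separatrices of the resonance $1/q$ split for a set of periods $q$ with bounded gaps.

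\medskip\noindent
MSC (2020): 37C83; 37B40; 37J40; 41A60.\\
Key words: Convex billiards, topological entropy, exponential asymptotics.
\end{abstract}

\section{Introduction}

Let $\Gamma\subset\R^2$ be a closed analytic curve of positive curvature $\kappa$, and let $f$ be the billiard map inside it. For an ellipse, $f$ is integrable and its topological entropy vanishes. A well known strengthening of Birkhoff's conjecture predicts that every other table has positive topological entropy. In this paper we prove the prediction for algebraic tables in general position, in an explicit sense and in every degree.

We look for chaos close to the boundary. In Lazutkin's parameter $\theta$, which has period one and satisfies $d\theta=\mathrm{const}\cdot\kappa^{2/3}ds$, consecutive reflection points obey
\begin{equation}\label{laz}
\theta_{k+1}-2\theta_k+\theta_{k-1}=O\big((\theta_{k+1}-\theta_k)^4\big).
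\end{equation}
The step $\theta_{k+1}-\theta_k$ is thus an adiabatic invariant. Near the orbits that close after $q$ reflections and one turn, its net change over a turn is exponentially small in $q$ \cite{MRT1}. If this change does not vanish identically, one expects a pendulum-like resonance. A pendulum is not chaotic, however. Entropy appears only if the separatrices split, and that effect is expected to be exponentially small in the inverse of the pendulum frequency, hence doubly exponentially small in $q$.

There are therefore two things to do. First we must find the exponentially small force which drives the pendulum. Here we follow the strategy of Betz, Joye and Teufel \cite{BJT} for above barrier reflection, see also \cite{BeTe}. They pass to the natural variable in which the adiabatic phase is linear, and locate the complex singularities closest to the real axis in that variable. The exponentially small term is then read off from the leading part of these singularities, with a constant depending only on a local exponent. Their errors are uniform enough to allow a second asymptotic analysis of the result. For billiards the natural variable is $\theta$, and the singularities are complex inflection points and cusps. The local problem is nonlinear. We treat it by complex matching rather than optimal truncation, and we show by the maximum principle that its constant is not zero.

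Secondly we must follow the separatrices of this pendulum into the complex domain, up to the height at which the force has grown to order one. There the return map converges to an automorphism of $\C^2$. An invariant curve of $f$ with rotation number $1/q$ would give this automorphism a separatrix connection, and Liouville's theorem forbids one. Our main results, Theorems~\ref{nocurve} and~\ref{entropy}, follow.

Let us compare with earlier work. Birkhoff's conjecture is known near ellipses \cite{KaSo,Ko}, for centrally symmetric tables \cite{BiMi} and for polynomial integrals \cite{Gl}. The recent preprints \cite{OA} prove it for smooth tables foliated by invariant curves near the boundary. These results exclude foliations or integrals, but they leave room for resonances with unsplit separatrices, and so give no entropy. Splitting and chaos are known for certain small perturbations of ellipses \cite{DeRa}, and for generic tables in spaces of smooth or analytic curves \cite{BDLGT,BFLS}. Genericity in such a space says nothing about a given table, nor about the curves of a given degree. For algebraic curves, Weinreich \cite{We} studies the degree growth of the complex billiard correspondence, which does not bound the real entropy from below. The size $q^{-3}e^{-\mathrm{const}\cdot q}$ of the resonant length differences was observed numerically in \cite{MRT2}, and our first step is consistent with it.

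Several tools are borrowed. The local constant comes from the \'Ecalle--Voronin invariant of a parabolic germ \cite{Ec,Vo}. Exponential kicks as the complex limit of a pendulum-like map, and Fourier analysis of almost periodic differences, go back to Lazutkin and Gelfreich \cite{La2,Ge}. The Liouville argument adapts that of Ushiki \cite{Us}. Combining local branches with Pl\"ucker's formula is familiar from \cite{Gl}. We do not settle the entropy conjecture for non-algebraic tables, nor for the algebraic ones excluded by (A2) below.

The paper is arranged as follows. Section~2 contains the assumptions and two results on the complex billiard map, Theorems~\ref{stokes} and~\ref{return}. Section~3 states the main theorems, and Section~4 gives the analysis behind them. Theorem~\ref{return} is proved in Section~5. The local model is studied in Section~6.

\section{The billiard map in the natural variable}

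From now on $\Gamma$ lies in an irreducible algebraic curve. Let $\Sigma$ be the normalization of its complex projective closure, so that the points of $\Sigma$ are the local branches. A branch has \emph{type} $(\nu,\nu')$ if it has multiplicity $\nu$ and meets its tangent line with multiplicity $\nu'$. Inflections have type $(1,\nu')$ with $\nu'\ge3$, and ordinary cusps have type $(2,3)$. A line is \emph{isotropic} if it contains one of the circular points $(1:\pm i:0)$. This includes the line at infinity. We assume:

\medskip\noindent
{\bf (A1)} $\Gamma$ is not an ellipse.

\smallskip\noindent
{\bf (A2)} Every branch of type other than $(1,2)$ is of one of two kinds. Either it is tangent to the line at infinity at a circular point, or its tangent is not isotropic and its exponent $r=\nu'/\nu$ satisfies $r\ge3/2$, $r\ne2$.

\medskip
Branches of the second kind are called \emph{critical}. A branch of type $(1,2)$ is called \emph{ordinary} if it is finite or has a non-isotropic tangent.

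Let $\xi_1,\xi_2$ be Cartesian coordinates, $\xi_\pm=\xi_1\pm i\xi_2$, and $m=d\xi_-/d\xi_+=e^{-2i\varphi}$, where $\varphi$ is the angle of the tangent. Then
\[
\Omega=\mathrm{const}\cdot(d\varphi)^4\,d\xi_+d\xi_-
\]
is a meromorphic differential of degree six on $\Sigma$, equal to $d\theta^6$ on $\Gamma$. Let $s$ be a local parameter at a branch. If the limit of $m$ is neither $0$ nor $\infty$, a complex Euclidean motion gives $\xi_1\asymp s^p$, $\xi_2\asymp s^{p'}$ with nonzero integers $p<p'$. In this case $\ord\Omega+6=4p'-2p$. Otherwise a translation, and possibly an exchange of $\xi_\pm$, give $\xi_+\asymp s^p$, $\xi_-\asymp s^{p'}$, and $\ord\Omega+6=p+p'$. Under (A2) the possibilities are these.
\begin{itemize}
\item Ordinary branches have $(p,p')=(1,2)$ or $(-1,1)$ in the first case, and $\ord\Omega=0$. In the second case they have $(p,p')=(1,2)$ and $\ord\Omega=-3$. We call the latter \emph{isotropic points}.
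\item Critical branches have $(p,p')=(\nu,\nu')$ or $(-\nu,\nu'-\nu)$ in the first case, and $\ord\Omega>-6$.
\item All other branches have $(p,p')=(-2,-1)$ in the first case, or $p+p'\le0$ in the second. Here $\ord\Omega\le-6$.
\end{itemize}

\begin{proposition}\label{strip}
Assume (A1) and (A2). There are $0<\delta_0<a<\infty$ and points $\theta_j^*=s_j+ia$ with $0\le s_1<\dots<s_n<1$, $n\ge1$, such that the following holds. Let $\mathcal S$ be the strip $-\delta_0<\im\theta<a+\delta_0$, slit vertically upwards from the points $\theta_j^*+\Z$. The parametrization $\gamma(\theta)$ of $\Gamma$ extends to a $1$-periodic holomorphic map from $\mathcal S$ to the ordinary branches, and tends to a critical branch as $\theta\to\theta^*_j$.
\end{proposition}

\begin{proof}
Let $|\im\theta|<a$ be the largest strip on which $\gamma$ is holomorphic with ordinary values. There $\gamma^*\Omega=d\theta^6$. Suppose first that $a<\infty$, and let $\im\theta^*=a$. The map $\gamma$ is Lipschitz for the line element $|\Omega|^{1/6}$, and points with $\ord\Omega\le-6$ are at infinite distance. So $\gamma$ tends to an ordinary or a critical branch as $\theta\to\theta^*$. In a suitable local parameter,
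\begin{equation}\label{puiseux}
s=(\theta-\theta^*)^{6/(\ord\Omega+6)}.
\end{equation}
At an ordinary branch the exponent is $1$ or $2$, and $\gamma$ extends. At a critical branch, (\ref{puiseux}) extends $\gamma$ to a slit disc and shows that $\theta^*$ is isolated. Compactness, reflection symmetry and maximality of $a$ give the claim.

It remains to exclude $a=\infty$. Let $E$ be the finite set of non-ordinary branches. If $E$ is empty, Pl\"ucker's formula $\sum(\nu+\nu'-3)=3(\deg+\,2\,\mathrm{genus}-2)$ shows that the curve is a conic. Otherwise Picard's theorem, applied to $\gamma:\C\to\Sigma\setminus E$, gives $\Sigma=\mathbb P^1$ and $|E|\le2$. Complex conjugation on $\Sigma$ fixes precisely the circle $\Gamma$, and so acts freely on $E$. Thus $E=\{0,\infty\}$ in a coordinate $w$.

Write $w\circ\gamma=e^F$ with $F$ entire. By (\ref{puiseux}), an isotropic point would give infinitely many totally ramified values of $F$, whereas an entire function has at most two. So there is no isotropic point, and $m$ is a monomial in $w$. Since $dm$ vanishes at ordinary branches at infinity, there are none of these either. Hence $d\xi_+$ has no zeros or poles on $\C^*$, so $\xi_+=cw^p+c'$, and $\Gamma$ is a circle. Both conclusions contradict (A1).
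\end{proof}

Near a critical branch with exponent $r$, the reflection law is governed by the \emph{model recursion}
\begin{equation}\label{model}
\Phi_r\big((t_{k+1}/t_k)^\alpha\big)+\Phi_r\big((t_{k-1}/t_k)^\alpha\big)=2r,\qquad
\Phi_r(X)=\frac{X^r-1}{X-1},\quad\alpha=\frac3{2r-1}.
\end{equation}
It is homogeneous, and we will see that it satisfies $t_{k+1}-2t_k+t_{k-1}=O((t_{k+1}-t_k)^4/t_k^3)$. So in the variable $w_k=t_k/(t_{k+1}-t_k)$ it is a real parabolic germ $T(w)=w+1+O(w^{-2})$ at infinity. Such a germ has Fatou coordinates $\psi_\pm(w)=w+O(1/w)$, defined for $|w|$ large and $|\arg(\pm w)|<3\pi/4$, with $\psi_\pm\circ T=\psi_\pm+1$ \cite{Mi}. On a lower half plane the map $\mathcal H=\psi_+\circ\psi_-^{-1}$ has the form $\mathcal H(z)=z+\sum_{k\ge1}h_ke^{-2\pi ikz}$. We define $b(r)$ by
\[
Y(z):=\mathcal H'(z)^{-1/3}=1+b(r)e^{-2\pi iz}+O(e^{4\pi\im z}),\qquad b(r)=\tfrac{2\pi i}3h_1 .
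\]

\begin{theorem}\label{stokes}
If $r\ge3/2$ and $r\neq2$, then $b(r)\ne0$.
\end{theorem}

Let $b_j$ be this constant for the branch at $\theta_j^*$. Choose
\[
c_0<s_1<c_1<\dots<s_n<c_n=c_0+1
\]
so that the lines $\re\theta=c_j$ contain no preimage of an isotropic point. Put $h=1/q$ and $N_j=\lfloor qc_j\rfloor$. We describe two consecutive reflection points by
\[
\theta=h(N_0+z),\qquad\theta'-\theta=h+h^2P,
\]
and write $\T$ for $f^q$ in these coordinates, with one turn subtracted. Finally let
\[
y_q=qa-\frac{\log q}{2\pi},\qquad\eps(y)=e^{-2\pi(y_q-y)}+\frac1{qa-y},\qquad B_q=\sum_{j=1}^nb_je^{2\pi iqs_j}.
\]

\begin{theorem}\label{return}
For every $M>0$ there is $L>0$ such that, for large $q$, the map $\T$ is holomorphic on $\{|\re z|\le M,\ -M\le\im z\le y_q-L,\ |P|\le M\}$ and has the following properties.
\begin{enumerate}
\item[(i)] $\T(z,P)=(z+P,P)+O(\eps(\im z))$.
\item[(ii)] $\T$ commutes with $f(z,P)=(z+1+hP,P+O(h^2))$, and preserves a holomorphic form $(1+O(h))\,dz\wedge dP$.
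\item[(iii)] Suppose that $e^{2\pi iqs_j}\to\omega_j$ along a sequence of $q$. In the variable $z-iy_q$, the map $\T$ then converges locally uniformly to
\[
\T_\infty=F_{c_n-s_n}\circ S_n\circ F_{s_n-s_{n-1}}\circ\dots\circ S_1\circ F_{s_1-c_0},
\]
where $F_\ell(z,P)=(z+\ell P,P)$ and $S_j(z,P)=(z,P+b_j\omega_je^{-2\pi iz})$.
\end{enumerate}
\end{theorem}

Note that $\T_\infty$ is an automorphism of $\C^2$.

\section{Description of a resonance}

We assume (A1) and (A2) throughout. For real $z$, the error term in Theorem~\ref{return}(i) is far larger than the force we are looking for. The next result identifies this force, with a small relative error, all the way from the real axis to the height $y_q-L$.

\begin{theorem}\label{pendulum}
Given $c,\eta>0$, there is $L>0$ such that the following holds for all large $q$ with $|B_q|\ge c$. For a suitable $z_q\in[0,1]$ put
\[
x=2\pi(z-z_q),\quad\lambda^2=4\pi|B_q|e^{-2\pi y_q},\quad\mu(x)=\lambda\cosh\tfrac{\im x}2,\quad H=2\pi(y_q-L).
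\]
Let $D$ be the increment of $x$ under $\T$. Then $\T(x,D)=(x+D,D+K(x,D))$, where $K$ is holomorphic and real for real arguments. For $|\re x|\le4\pi$, $|\im x|\le H$ and $|D|\le1$ we have
\begin{equation}\label{R}
\mu\le\eta,\qquad|K(x,D)-\lambda^2\sin x|\le\eta\,(\mu^2+|D|^2).
\end{equation}
\end{theorem}

By an invariant curve we mean a non-contractible simple closed curve in the phase cylinder which is invariant under $f$. By Birkhoff's theorem it is a Lipschitz graph over $\theta$.

\begin{theorem}\label{nocurve}
Let $c>0$. For all large $q$ with $|B_q|\ge c$, the billiard map has no invariant curve of rotation number $1/q$. If $c$ is small enough, any $n$ consecutive integers include one with $|B_q|\ge c$.
\end{theorem}

\begin{theorem}\label{entropy}
The billiard map has positive topological entropy. More precisely, every neighbourhood of the boundary of the phase cylinder contains a compact invariant set with positive topological entropy.
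\end{theorem}

\begin{proof}
By \cite{La1}, smooth invariant curves with rotation numbers tending to zero accumulate at the boundary. Choose two of them in the given neighbourhood, whose rotation numbers enclose some $1/q$ covered by Theorem~\ref{nocurve}. Between them, $f$ is an area preserving monotone twist map of a closed annulus. Angenent \cite{An} proved that such a map, if its entropy vanishes, has an invariant curve for every rotation number between those of the two boundaries. So the entropy is positive.
\end{proof}

By Katok's theorem \cite{Ka}, there are then horseshoes and transverse homoclinic points arbitrarily close to the boundary.

\begin{corollary}
The conclusion of Theorem~\ref{entropy} holds for the following tables.
\begin{enumerate}
\item[(i)] Every oval of positive curvature on a nonsingular complex projective curve of degree at least three which has no isotropic inflectional tangent. In each degree this covers all curves outside a proper algebraic subset.
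\item[(ii)] Every table whose support function is a trigonometric polynomial of degree $N\ge2$, and whose radius of curvature is positive on $\R$ and has only simple complex zeros. Examples are the support functions $1+\epsilon\cos N\varphi$ with $0<|\epsilon|<1/(N^2-1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i), (A2) is immediate. The condition is Zariski open, and a generic projective image of any nonsingular curve satisfies it. In (ii), $d\xi_\pm=\rho\,e^{\pm i\varphi}d\varphi$, where $\rho$ is the radius of curvature. For $e^{i\varphi}\in\C^*$ the tangent is not isotropic, and the type is $(2,3)$ at the zeros of $\rho$ and $(1,2)$ elsewhere. At $e^{i\varphi}=0,\infty$ the functions $\xi_\pm$ have poles of orders $N-1$ and $N+1$. These two branches are therefore tangent to the line at infinity at the circular points. The cusps show that (A1) holds.
\end{proof}

\section{Rigorous analysis of the separatrices}

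In this section we prove Theorems~\ref{pendulum} and~\ref{nocurve}. We first record a consequence of (\ref{laz}). A periodic orbit with rotation number $1/q$ has a step of size at most $h$. All its steps then agree up to a factor $1+O(h^2)$, and their sum is one. Hence
\begin{equation}\label{periodic}
P=O(h)\quad\text{on every periodic orbit of rotation number }1/q.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{pendulum}]
Fix a large $M$. We shrink the domain by bounded amounts without comment, and let $H_0=y_q-L_0$ denote its height, with $L_0$ a large constant. By Theorem~\ref{return}(i) and Rouch\'e's theorem, the increment $d$ of $z$ can replace $P$ as a coordinate. We have $P=G(z,d)=d+O(\eps)$ and $\T(z,d)=(z+d,d+k(z,d))$ with $k=O(\eps)$. By Cauchy's inequalities the same bounds hold for derivatives of the error terms. Put $k_0(z)=k(z,0)$. It is real on $\R$, so it extends to $|\im z|\le H_0$ by reflection, and so does $k$.

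The invariant form has density $1+O(\eps)$ in these coordinates. At $d=0$ the Jacobian of $\T$ is therefore $1+\partial_dk-k_0'=1+O(\eps k_0)$. It follows that
\begin{equation}\label{kd}
|k(z,d)-k_0(z)|\le C|d|\max_{|u-z|\le1}|k_0(u)|+C\eps|d|^2 .
\end{equation}

Next we show that $k_0$ is almost periodic. The $\T$-orbit of $(z,0)$ has positions $z_0=z_1=z$ and $z_2=z+k_0$, with $k_0=k_0(z)$. The corresponding values of $P$ are
\[
P_0=G(z,0),\quad P_1=G(z,k_0),\quad P_2=G\big(z+k_0,\,k_0+k(z,k_0)\big).
\]
Thus $P_1-P_0=O(k_0)$ and $P_2-2P_1+P_0=O(\eps k_0)$. By Theorem~\ref{return}(ii), the points $\tilde z_i=z_i+1+hP_i$ are again positions of an orbit. So $\tilde z_2-2\tilde z_1+\tilde z_0=k(\tilde z_0,\tilde z_1-\tilde z_0)$, which gives
\begin{equation}\label{almost}
k_0(\tilde z_0)=k_0(z)\,(1+O(h\eps)),\qquad\tilde z_0=z+1+O(h\eps).
\end{equation}

We also need the mean of $k_0$. For real $z$, the orbit of $(z,0)$ traces a closed $q$-gon which obeys the reflection law except at its base point. Let $\mathcal L(z)$ be its length, the loop function of \cite{MaMe}. Its derivative with respect to arc length is the difference of the cosines of the two angles at the base point. These are the angles of chords with steps $h+h^2P_1$ and $h+h^2P_0$. Hence $\mathcal L'(z)=\mathrm{const}\cdot h^4k_0(z)(1+o(1))$, with a nonzero constant. The inscribed $q$-gon of maximal length is a periodic orbit. By (\ref{periodic}) it has two consecutive vertices $z'\in[-1,1]$ and $z''=z'+1+o(1)$, and $\mathcal L(z')=\mathcal L(z'')$. Therefore
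\begin{equation}\label{mean}
\int_{z'}^{z''}k_0(z)(1+o(1))\,dz=0 .
\end{equation}

Now define
\begin{align*}
\mathcal N&=e^{-2\pi y_q}+\max\{|k_0(z)|e^{-2\pi|\im z|}:\ |\re z|\le1,\ |\im z|\le H_0\},\\
A(y)&=\int_{iy}^{iy+1}k_0(z)e^{2\pi iz}\,dz .
\end{align*}
By (\ref{almost}), $|k_0|\le C\mathcal Ne^{2\pi|\im z|}$ on the whole domain. By Cauchy's inequality,
\[
|k_0(z+1)-k_0(z)|\le Ch\,\eps(\im z)\,\mathcal Ne^{2\pi\im z}\qquad(0\le\im z\le H_0-1).
\]
So $|A'(y)|\le Ch\eps(y)\mathcal N$, and $h\int_0^{H_0}\eps=O(h\log q)$. For the map $\T_\infty$, expansion to first order in $e^{-2\pi iz}$ gives
\begin{equation}\label{kinf}
k_\infty(z,d)=Be^{-2\pi iz}\big(1+O(|e^{-2\pi iz}|+|d|)\big),\qquad B=\textstyle\sum_jb_j\omega_j .
\end{equation}
Theorem~\ref{return}(iii) thus yields $A(H_0-1)=(B_q+o(1))e^{-2\pi y_q}$. With $A_q=B_qe^{-2\pi y_q}$ we conclude that $A(y)=A_q+o(\mathcal N)$, uniformly for $0\le y\le H_0-1$.

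Consider any sequences $q\to\infty$ and $y\ge0$ with $y_q-y\to\infty$. The functions $k_0(z+iy)/(\mathcal Ne^{2\pi y})$ form a normal family, and their limits are $1$-periodic. If $y\to\infty$, a limit is $O(e^{2\pi\im z})$ on the whole plane, hence a multiple of $e^{-2\pi iz}$. If $y$ stays bounded we may take $y=0$. A limit is then $O(e^{2\pi|\im z|})$, real on $\R$, and of mean zero by (\ref{mean}). In both cases it is determined by the limit of $A(y)/\mathcal N$. This proves
\begin{equation}\label{k0}
k_0(z)=A_qe^{-2\pi iz}+\bar A_qe^{2\pi iz}+o\big(\mathcal Ne^{2\pi|\im z|}\big)
\end{equation}
as $q\to\infty$ and $y_q-|\im z|\to\infty$.

Suppose that $\mathcal Ne^{2\pi y_q}\to\infty$ along a subsequence. Since $k_0$ is bounded, the maximum defining $\mathcal N$ is then attained at points with $y_q-|\im z|\to\infty$. This contradicts (\ref{k0}). Hence $\mathcal N=O(e^{-2\pi y_q})=O(|A_q|)$. Choose $z_q$ so that the two main terms of (\ref{k0}) add up to $2|A_q|\sin x$, and put $D=2\pi d$, $K=2\pi k$. For $L$ and $q$ large, $\mu$ and $\eps$ are as small as we wish. Now (\ref{R}) follows from (\ref{kd}) and (\ref{k0}).
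\end{proof}

Let $\eta$ be small. By (\ref{R}), the real fixed points of $\T$ with $|x|<7\pi/2$ lie on $D=0$, one within $O(\eta)$ of each multiple of $\pi$. Cauchy's inequalities give $\partial_xK=\pm\lambda^2(1+O(\eta))$ and $\partial_DK=O(\eta\lambda)$ at these points. So the fixed points near even multiples of $\pi$ are hyperbolic, and the others have non-real eigenvalues.

The form of the map and the estimate (\ref{R}) are preserved by $x\mapsto2\pi-x$ and by translations of size $O(\eta)$. They are also preserved by passing to $\T^{-1}$, with $D$ now the increment under $\T^{-1}$. Indeed, the reversed orbit satisfies
\[
x_{i+2}-2x_{i+1}+x_i=K(x_{i+2},x_{i+1}-x_{i+2}),
\]
which can be solved for $x_{i+2}$ by Rouch\'e's theorem. Each of these changes multiplies $\eta$ by a constant and shrinks the domain slightly.

The separatrix of the pendulum is the graph of $g_0(x)=2\lambda\sin(x/2)$. The true unstable manifold stays close to it on a very tall domain.

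\begin{lemma}\label{graph}
For every small $\delta>0$ there is $\eta>0$ with the following property. Suppose that (\ref{R}) holds, that $H$ is large, and that $K(0,0)=0$. Then the unstable manifold of the origin contains the graph of a holomorphic function $g$ on
\[
\mathcal D=\{|\re x|<3\pi/2,\ \ |\im x|+(\re x)^2<H-3\}.
\]
This graph is invariant under $\T^{-1}$, and $|g/g_0-1|\le\delta e^{(\re x)^2}$.
\end{lemma}

\begin{proof}
The constants below are absolute. Put $u=\re x$. Then
\[
\re g_0=2\mu\sin\tfrac u2,\qquad\im g_0=2\mu\cos\tfrac u2\tanh\tfrac{\im x}2,\qquad\re g_0'=\mu\cos\tfrac u2 .
\]
We will use the elementary inequality
\begin{equation}\label{elem}
2\cos\tfrac u2+4u\sin\tfrac u2\ge2\qquad(|u|\le3\pi/2).
\end{equation}
Along the vector field $g_0$, the function $|u|$ grows at rate at least $\mu$ near the sides of $\mathcal D$. By (\ref{elem}), so does $|\im x|+u^2$ near the top and bottom. Hence for $x\in\mathcal D$ the disc of radius $c|g_0(x)|$ about $x-g_0(x)$ lies in $\mathcal D$.

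Let $\mathcal G$ be the set of holomorphic $g$ on $\mathcal D$ which are real on $\R$ and satisfy the stated bound. Take $g\in\mathcal G$ and $x'\in\mathcal D\setminus\{0\}$. On the disc associated with $x'$ we have $|g-g_0(x')|\le C(\delta+\eta)|g_0(x')|$. By Rouch\'e's theorem, $x+g(x)=x'$ has exactly one solution $x$ there. We define the transformed graph by $\tilde g(x')=g(x)+K(x,g(x))$.

We claim that $\tilde g\in\mathcal G$. Since $\lambda^2\sin x=g_0g_0'$, we have
\[
|K(x,D)-g_0g_0'|\le C\eta\mu|g_0|\qquad\text{for }|D|\le2|g_0|.
\]
For $|x|\ge1$ this is (\ref{R}), because $|g_0|\asymp\mu$. For $|x|\le1$ it follows from (\ref{R}), $K(0,0)=0$ and the Schwarz lemma. Write $\rho=g(x)/g_0(x)$ and $\tilde\rho=\tilde g(x')/g_0(x')$. From $g_0(x')=g_0(x)(1+\rho g_0'+O(\mu^2))$ we get
\[
\tilde\rho-1=(\rho-1)\big(1-(1+\rho)g_0'\big)+O(\eta\mu).
\]
Also $(\re x')^2=u^2+2u\re g_0+O((\delta+\eta)\mu)$. By (\ref{elem}), $2\re g_0'+2u\re g_0\ge2\mu$. Therefore
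\[
|\tilde\rho-1|e^{-(\re x')^2}\le(1-\mu)\,|\rho-1|e^{-u^2}+C\eta\mu\le\delta
\]
if $\delta$ is small and $C\eta\le\delta$. The singularity of $\tilde g$ at $0$ is removable, and the claim follows.

The set $\mathcal G$ is convex and compact for locally uniform convergence, and $g\mapsto\tilde g$ is continuous. The Schauder--Tychonoff theorem gives a fixed point $g$. Its graph is invariant and passes through the origin with multiplier $1+g'(0)>1$. So it is the analytic continuation of the local unstable manifold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nocurve}]
The vector $(B_q,\dots,B_{q+n-1})$ is the image of $(b_je^{2\pi iqs_j})_j$ under a fixed invertible Vandermonde matrix. With Theorem~\ref{stokes}, this proves the last assertion.

Fix $\delta$ small, then $\eta$, then $L$. Suppose that an invariant curve $\mathcal C$ of rotation number $1/q$ exists for infinitely many $q$ with $|B_q|\ge c$.

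\emph{A connection for finite $q$.} The curve $\mathcal C$ contains a periodic orbit. By (\ref{periodic}), its points are fixed points of $\T$, spaced by $2\pi+o(1)$ in $x$. A fixed point with non-real eigenvalues cannot lie on an invariant Lipschitz graph. So $\mathcal C$ contains the hyperbolic points near $0$ and $2\pi$, and no fixed point between them. The arc between them is therefore a heteroclinic connection. We pass to a subsequence, and replace $\T$ by $\T^{-1}$ if necessary, so that the motion on this arc is to the right.

Apply Lemma~\ref{graph} to $\T$ at the first point, and to $\T^{-1}$ at the second point in the variable $2\pi-x$. We obtain a function $F^u$ giving the next position on the unstable graph, and a function $F^s$ giving the previous position on the stable graph. The connection implies
\begin{equation}\label{connect}
F^s\circ F^u=\mathrm{id}
\end{equation}
near $x=\pi$. By analytic continuation, (\ref{connect}) holds for $|\re x-\pi|<1$ and $0\le\im x\le H-C$.

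\emph{The limit.} Put $X=x+2i\log\lambda$. Up to a bounded translation, this is $2\pi(z-iy_q)$. Along a further subsequence $\T$ converges to an automorphism $\T_\infty$ of $\C^2$. By (\ref{kinf}), for $\im X\ll0$ and small $D$ it is described by
\[
K_\infty(X,D)=\tfrac i2e^{-iX}\big(1+O(|e^{-iX}|+|D|)\big),
\]
and the same holds for its inverse. Moreover $g_0\to ie^{-iX/2}$. By Montel's theorem we may assume that both graphs converge, and (\ref{connect}) persists. So the two limit graphs share an open piece which contains a point together with its image.

Put $v=-2e^{iX/2}$. The unstable graph lies over a region containing the far part of the sector $|\arg(-v)|\le7\pi/10$. On it $\T_\infty$ acts as $v\mapsto v+1+O(\delta)$. Backward orbits thus satisfy $|v_{-i}|\ge c(|v|+i)$, and $D=O(1/|v|)$ along them. The quantity $D^2+e^{-iX}$ changes by $O(|v|^{-4})$ in one step and tends to zero along backward orbits. It is therefore $O(|v|^{-3})$, and the map on the graph is in fact
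\[
F(v)=v+1+O(1/|v|).
\]
On a slightly smaller sector $F'=1+O(|v|^{-2})$. Hence the limit $t(v)=\lim_i(F^{-i}(v)-F^{-i}(v_0))$ exists, with $t\circ F=t+1$ and $t'=1+O(1/|v|)$. It is univalent far out in that sector, and its image contains the far part of $|\arg(-t)|\le5\pi/8$.

Parametrize the graph by $t$, and extend by $W^u(t+1)=\T_\infty W^u(t)$. Since $\T_\infty$ is an automorphism, $W^u:\C\to\C^2$ is entire and injective. Its $X$-component satisfies
\begin{equation}\label{decay}
e^{-iX}\to0\qquad\text{as }|t|\to\infty,\ |\arg(-t)|\le5\pi/8 .
\end{equation}
In the same way, the stable graph gives an injective entire map $W^s$ for which (\ref{decay}) holds in $|\arg t|\le5\pi/8$.

\emph{The contradiction.} The common piece of the graphs determines an irreducible curve $Z$ in the analytic set $\{(t,t'):W^u(t)=W^s(t')\}$. Both projections are injective on $Z$. So $Z$ is the graph of an injective holomorphic function $\tau$ on a domain $U\subset\C$, and $\tau(t+1)=\tau(t)+1$ on an open set. Since $Z$ is closed, $\tau\to\infty$ at every finite boundary point of $U$. Extend $1/\tau$ by zero near such a point. By Rad\'o's theorem, a continuous function which is holomorphic off its zero set is holomorphic. So these points are poles of $\tau$. Thus $\tau$ is an injective meromorphic function on $\C$, hence a M\"obius map, and it commutes with $t\mapsto t+1$. It is therefore a translation.

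We have shown that $W^u(t)=W^s(t+\mathrm{const})$ for all $t$. The two sectors cover a neighbourhood of infinity. So $e^{-iX}$, evaluated on $W^u$, is an entire function without zeros which tends to zero at infinity. This contradicts Liouville's theorem.
\end{proof}

\section{Passage along the singularities}

We now prove Theorem~\ref{return}. Write $\Delta^2$ for the second difference in $k$. Let $\operatorname{dist}(\theta)$ be the distance from $\theta$ to the set of all points $\theta_j^*+\Z$. We decrease $\delta_0$ slightly, so that the estimates below are uniform on $\mathcal S$.

\begin{lemma}\label{recur}
The billiard map extends holomorphically to pairs with $\theta_k\in\mathcal S$ and $|\theta_{k+1}-\theta_k|\le c\operatorname{dist}(\theta_k)$, if a second chart is used over small discs around the isotropic points. There is a smooth function $\hat\theta$ on this phase space, equal to $\theta_k$ outside the discs, such that along orbits
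\begin{equation}\label{second}
|\Delta^2\hat\theta_k|\le C\,|\hat\theta_{k+1}-\hat\theta_k|^4/\operatorname{dist}(\hat\theta_k)^3 .
\end{equation}
In the variable $t=q(\theta-\theta_j^*)$, the recursion converges locally uniformly to (\ref{model}) as $q\to\infty$.
\end{lemma}

\begin{proof}
Let $\varphi(\theta,\theta')$ be the angle of the chord, a symmetric function. The reflection law is
\begin{equation}\label{reflect}
\varphi(\theta_k,\theta_{k+1})+\varphi(\theta_k,\theta_{k-1})=2\varphi(\theta_k,\theta_k).
\end{equation}
At a finite, non-isotropic ordinary point, the implicit function theorem expresses $\Delta^2\theta_k$ as a holomorphic function of $\theta_k$ and $(\theta_{k+1}-\theta_{k-1})^2$. In arc length, the chord from $s$ to $s+d$ has angle $\varphi+\kappa d/2+\kappa'd^2/6+O(d^3)$. So $\Delta^2s=-\frac{2\kappa'}{3\kappa}d^2+O(d^4)$, and the quadratic term cancels in the variable $\theta$. This is (\ref{laz}). The cancellation persists under analytic continuation.

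At an ordinary point at infinity take $s=1/\xi_1$. The angle of a chord is $ss'$ times a holomorphic nonvanishing function of $(s,s')$. After division by $s_k$, equation (\ref{reflect}) is again regular, and the same conclusion holds.

At an isotropic point we may assume that $m$ has a simple zero. Then $\sigma=\sqrt m$ is a local coordinate in the $\theta$-plane, by (\ref{puiseux}). The slope $\Delta\xi_-/\Delta\xi_+$ of a chord equals $(m+m')/2+(m-m')^2S(m,m')$, with $S$ holomorphic. Write the slopes of three consecutive chords as $\sigma_-^2,\sigma_0^2,\sigma_+^2$. By (\ref{reflect}), the endpoints of the middle chord have $m=\sigma_-\sigma_0$ and $m'=\sigma_0\sigma_+$. Inserting this and dividing by $\sigma_0$ gives
\[
\sigma_+-2\sigma_0+\sigma_-=-2\sigma_0(\sigma_+-\sigma_-)^2S(\sigma_-\sigma_0,\sigma_0\sigma_+).
\]
This recursion is regular at the origin, and it provides the second chart.

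Let $\vartheta_{k+1/2}$ be the value of $\theta$ at which $\sigma^2$ equals the slope of the chord $(\theta_k,\theta_{k+1})$. On an annulus around the isotropic point, $\vartheta_{k+1/2}$ differs from $(\theta_k+\theta_{k+1})/2$ by the square of the step times a holomorphic function. A term of this kind has a second difference of fourth order in the step, also after multiplication by a smooth cutoff. So $\vartheta$ satisfies (\ref{laz}) on the annulus, and hence on the disc. We define $\hat\theta_k$ by interpolating, with a cutoff on the annulus, between $(\vartheta_{k-1/2}+\vartheta_{k+1/2})/2$ inside and $\theta_k$ outside.

Finally consider a finite critical branch. By (\ref{puiseux}),
\[
\xi_1\sim c\,(\theta-\theta_j^*)^\alpha,\qquad\xi_2\sim c'(\theta-\theta_j^*)^{\alpha r},
\]
on any sector of bounded opening. Put $\theta-\theta_j^*=\epsilon t$, with $t$ near $1$ and $\epsilon\to0$ in such a sector. The slopes tend to zero. After division by $(c'/c)\epsilon^{\alpha(r-1)}$, equation (\ref{reflect}) converges uniformly to (\ref{model}). For a critical branch at infinity, $(r,\alpha)$ is replaced by $(1-r,-\alpha)$. This gives the same equation, because $\Phi_{1-r}(1/X)=1-\Phi_r(X)$. The implicit function theorem applies uniformly in $\epsilon$. So (\ref{laz}) holds for $t$ with a uniform constant, and also for the model. Scaling back gives (\ref{second}).
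\end{proof}

Fix $j$, let $k_j=\lfloor qs_j\rfloor$, and put $t_k=q(\hat\theta_k-\theta_j^*)$. We follow an orbit from time $N_{j-1}$ to time $N_j$.

\begin{lemma}\label{passage}
Given $M$, there are $\delta,R,C>0$ such that the following holds for large $q$. Let $|\re\zeta|\le M$, $R\le\varrho:=-\im\zeta\le qa+M$ and $|l-1|\le\delta$. Suppose that $t_k=t_k^0:=\zeta+(k-k_j)l$ for $k=N_{j-1}$ and $k=N_{j-1}+1$. Then the orbit exists up to time $N_j+2$, and its endpoint depends holomorphically on $(\zeta,l)$. With $n_k=|k-k_j|+\varrho$ we have
\begin{equation}\label{pass}
|t_k|\ge n_k/C,\qquad|\Delta^2t_k|\le Cn_k^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
For $\delta$ small and $R$ large, $|t_k^0|\ge n_k/4$. Suppose that up to some time $|t_k-t_k^0|\le\delta n_k$ and $|t_{k+1}-t_k-l|\le\delta$. Then the orbit stays in $\mathcal S$, passes below $\theta_j^*$, and keeps away from the other critical points. So (\ref{second}) gives (\ref{pass}) up to that time, with $C$ independent of $\delta$ and $R$. Summing twice we obtain
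\begin{align*}
|t_{k+1}-t_k-l|&\le Cn_k^{-2},&|t_k-t_k^0|&\le Cn_k^{-1}&&(k\le k_j),\\
|t_{k+1}-t_k-l|&\le C\varrho^{-2},&|t_k-t_k^0|&\le Cn_k\varrho^{-2}&&(k\ge k_j).
\end{align*}
For $R$ large these improve on the hypothesis, and induction on $k$ applies. At both ends the orbit is within $O(\delta)$ of the lines $\re\theta=c_{j-1},c_j$, where $\hat\theta=\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{return}]
Put $z_k=q\theta_k-k$ and $P_k=q(z_{k+1}-z_k)$. Then $\T$ is the composition of the $n$ maps which send $(z,P)$ at time $N_{j-1}$ to $(z',P')$ at time $N_j$. Let $\ell^-=h(k_j-N_{j-1})$ and $\ell^+=h(N_j-k_j)$. Lemma~\ref{passage} applies, with a larger $M$, to
\[
l=1+hP,\qquad\zeta=z+\ell^-P+k_j-q\theta_j^*.
\]
Let $V_j(z)$ be the value of $P'$ when $P=0$. By (\ref{pass}), the total change of the step $t_{k+1}-t_k$ is $O(\varrho^{-2})$. So $|V_j|\le Cq/\varrho^2$. For fixed $\zeta$, this change is holomorphic in $|l-1|\le\delta$, and its $l$-derivative at $l=1+O(h)$ is also $O(\varrho^{-2})$. Moreover $\sum_k|k-k_j|\,|\Delta^2t_k|=O(1/\varrho)$. Summation by parts now gives
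\begin{equation}\label{kick}
P'=P+V_j(z+\ell^-P)+O(\varrho^{-2}),\qquad z'=z+\ell^-P+\ell^+P'+O(\varrho^{-1}).
\end{equation}

We determine $V_j$. Shifting the index of the orbit of $(z,0)$ by one gives the orbit of $(z+1,O(h^2))$, and changes $P'$ by $O(h^2)$. Cauchy's inequality on $|P|\le1$ then gives
\begin{equation}\label{DV}
V_j(z+1)-V_j(z)=O(h^2+h\varrho^{-2})\qquad(\varrho\ge R+1).
\end{equation}
Let $\im z\le y_q$. Take the rectangle of width one, centred horizontally at $z$, whose bottom is at a bounded negative height and whose top is at height $qa-R-1$. Then
\[
V_j(z)=\oint\frac{V_j(u)\,du}{1-e^{-2\pi i(u-z)}} .
\]
The bottom contributes $O(h)$, because $V_j=O(h)$ there. The two vertical sides together contribute $O(h)$, by (\ref{DV}). Expanding the kernel on the top side we find
\begin{equation}\label{fourier}
V_j(z)=\sum_{k\ge1}\int_{\rm top}V_j(u)e^{2\pi ik(u-z)}\,du+O(h).
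\end{equation}
The terms with $k\ge2$ add up to $O(qe^{-4\pi(qa-\im z)})=O(h)$.

On the top side $\zeta$ is bounded. By Lemmas~\ref{recur} and~\ref{passage}, the functions $t_{k_j+k}(\zeta)$ converge along subsequences to a holomorphic family of solutions of (\ref{model}) which satisfies the same estimates. The step at time $k_j+k$ differs from the final step $1+hV_j$ by $O(k^{-2})$. Lemma~\ref{step} below identifies the final step of the limit, and shows that $hV_j\to Y(\zeta)-1$ uniformly on the top side. Evaluating the first term of (\ref{fourier}), we obtain
\[
V_j(z)=(b_j+o(1))\,e^{2\pi iqs_j}e^{-2\pi i(z-iy_q)}+O(h)\qquad(\im z\le y_q).
\]
Insert this in (\ref{kick}) and compose the $n$ maps. Since $\varrho\ge(\log q)/2\pi$, we get (i) and (iii).

The formula for $f$ in (ii) is (\ref{laz}). The real billiard map preserves the form $\partial_\theta\partial_{\theta'}|\gamma(\theta')-\gamma(\theta)|\,d\theta\wedge d\theta'$. Since $\kappa^2(ds/d\theta)^3$ is constant, its density is $\mathrm{const}\cdot(\theta'-\theta)(1+O(\theta'-\theta))$. It is holomorphic near the line $\re\theta=c_0$. Invariance and commutation extend to complex points by the identity theorem.
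\end{proof}

\section{Asymptotic behaviour of the model recursion}

Two facts about (\ref{model}) remain to be shown. The first relates the change of the step to the function $Y$.

\begin{lemma}\label{step}
Let $t_k(\zeta)$, $k\in\Z$, be a holomorphic family of solutions of (\ref{model}). Suppose that it satisfies the estimates of Lemma~\ref{passage} and its proof, with $l=1$, $k_j=0$ and $R$ large. Then $t_{k+1}-t_k\to Y(\zeta)$ as $k\to+\infty$.
\end{lemma}

\begin{proof}
Put $d_k=t_{k+1}-t_k$ and $w_k=t_k/d_k$. As $k\to-\infty$ we have $d_k\to1$ and $w_k-k\to\zeta$. So $\psi_-(w_0)=\zeta$. As $k\to+\infty$, it follows that $w_k-k\to\mathcal H(\zeta)$, while $d_k$ tends to a limit $d_\infty(\zeta)$ close to $1$.

The model describes lines $\xi_2=m\xi_1+\beta$ which are reflected at the curve $\xi_2=\xi_1^r$, $\xi_1=t^\alpha$, by the rule $m\mapsto2r\xi_1^{r-1}-m$. At the point of reflection
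\[
dm\wedge d\beta=(r\xi_1^{r-1}-m)\,dm\wedge d\xi_1,
\]
so this form is invariant. In the variables $(t_k,t_{k+1})$ it is homogeneous of degree $\alpha(2r-1)=3$ and vanishes simply on the diagonal. Up to a constant factor it is therefore $(1+O(1/w_k))\,d_k^2\;dw_k\wedge d(d_k)$.

Pull it back to the two-parameter family of solutions $\epsilon\,t_k(\zeta)$. The result does not depend on $k$. It tends to $\epsilon^2\,d\zeta\wedge d\epsilon$ as $k\to-\infty$, and to $\epsilon^2d_\infty^3\mathcal H'\,d\zeta\wedge d\epsilon$ as $k\to+\infty$. Hence $d_\infty^3\mathcal H'=1$.
\end{proof}

The second fact is that the first Fourier coefficient of $\mathcal H$ does not vanish.

\begin{proof}[Proof of Theorem~\ref{stokes}]
We use the coordinate $m=\Phi_r(X)$, where $X=(1+1/w)^\alpha$. Then $m=r+c/w+O(w^{-2})$ with $c>0$, so $\im m>0$ corresponds to $\im w<0$. By (\ref{model}), $T=\iota_2\circ\iota_1$ with the involutions
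\[
\iota_1:\Phi_r(X)\mapsto\Phi_r(1/X),\qquad\iota_2:m\mapsto2r-m .
\]
In the variable $w$ we have $\iota_1(w)=-1-w$ and $\iota_2(w)=-w+O(w^{-2})$. Since $\iota_2$ conjugates $T$ to its inverse, $\psi_-=-\psi_+\circ\iota_2$.

We first extend $T$ to a large domain. The identities $\Phi_r(1/X)=X^{1-r}\Phi_r(X)$ and $\Phi_r(1/X)-1=X^{-r}(\Phi_r(X)-1)$ show that $\iota_1$ preserves
\[
E(m)=\log(m-1)-\frac r{r-1}\log m,\qquad E'(m)=\frac{r-m}{(r-1)\,m\,(m-1)} .
\]
This is a Schwarz--Christoffel map. It sends the upper half plane conformally onto the strip $-\pi/(r-1)<\im E<\pi$, slit along $(-\infty,E(r)]$. The intervals $(1,r)$ and $(r,\infty)$ go to the upper and lower edges of the slit. The interval $(0,1)$ goes to the top of the strip, and $(-\infty,0)$ to its bottom. In the upper half plane define
\[
I=\{0<\im E<\pi\},\qquad\mathcal C=\{\im E=0\},\qquad U=\{-\pi<\im E<0\}.
\]
The arc $\mathcal C$ joins $r$ to $0$, and $I$ is the bounded domain between $\mathcal C$ and $[0,r]$. The boundary of $U$ consists of $[r,\infty]$, $\mathcal C$, and an arc $\mathcal C'$ from $0$ to $\infty$. For $r>2$ this arc is the negative axis. For $r<2$ it is the curve $\im E=-\pi$ in the open upper half plane.

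The quadrant $Q=\{\re m\ge r,\ \im m>0\}$ lies in $U$. Indeed, on $Q$ we have $\tan\arg(m-1)\le\frac r{r-1}\tan\arg m$. By concavity of the arctangent, $\im E<0$. Also $\im E>-\arg m/(r-1)>-\pi$, because $r\ge3/2$. In particular $\re m<r$ on $\bar I\setminus\{r\}$ and on $\mathcal C'$.

Define the anti-holomorphic reflections $R_1(m)=E^{-1}(\overline{E(m)})$, which maps $U$ into $I$, and $R_2(m)=2r-\bar m$. Then $R_2\circ R_1$ continues $T$ to $U$. It is continuous on the closure of $U$ in the sphere, and maps $\bar U\setminus\{r\}$ into a bounded part of $\{\re m>r,\ \im m\ge0\}$. By Schwarz reflection, $T$ is a bounded self-map of the half plane $\re m>r$. Its iterates converge to $r$ on an attracting petal, hence on the whole half plane by Vitali's theorem. So the equation $\psi_+\circ T=\psi_++1$ extends $\psi_+$ holomorphically to $U$, and continuously to $\bar U\setminus\{r\}$.

Put $u=-\im\psi_+$. This function is harmonic, invariant under $T$, and zero on $(r,\infty)$. It is positive on $U$, because orbits remain in the upper half plane, and $\im\psi_+$ has the sign of $\im w$ when $\re w$ is large. Now consider
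\[
v=u-u\circ R_2\qquad\text{on}\qquad\mathcal U=U\cap\{\re m<r\}.
\]
The domain $\mathcal U$ is bounded by $\mathcal C$, $\mathcal C'$ and the ray $\re m=r$, $\im m>0$. On the ray $v=0$. On $\mathcal C$ we have $R_2=T$, so $v=0$ there as well. On $\mathcal C'$ there are two cases.
\begin{itemize}
\item If $r>2$, then $R_2m$ is real while $R_1m\in I$. So $u\circ R_2=0<u$, and $v>0$.
\item If $r<2$, then $R_1m\in(0,1)$ while $R_2m\in Q$. So $u=0<u\circ R_2$, and $v<0$.
\end{itemize}
Near $m=r$ we have $u\circ R_2=-\im\psi_-$, that is,
\[
v=-\im\big(\mathcal H(z)-z\big),\qquad z=\psi_-(m).
\]
Thus $v$ is bounded on $\mathcal U$. By the maximum principle it has no zero in $\mathcal U$. In particular $\mathcal H$ is not the identity.

Let $h_k$ be the first nonzero coefficient of $\mathcal H(z)-z$. Near $m=r$, the arc $\mathcal C$ is given by $\iota_1(m)=\bar m$, that is, $\re w=-1/2$. The ray is given by $\iota_2(m)=\bar m$, that is, $\re w=o(1)$. So $\psi_-(\mathcal U)$ contains the horizontal segments $-0.45\le\re z\le-0.05$ for $\im z\ll0$. On them
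\[
v=-\im\big(h_ke^{-2\pi ikz}(1+o(1))\big).
\]
If $k\ge2$, this changes sign on every horizontal segment of length $0.4$ with $\im z\ll0$, which is impossible. Hence $k=1$, and $b(r)\ne0$.
\end{proof}

\begin{thebibliography}{BDLGT}

\bibitem[An]{An} S.\ Angenent. \emph{A remark on the topological entropy and invariant circles of an area preserving twistmap}, in Twist Mappings and Their Applications, IMA Vol.\ Math.\ Appl.\ {\bf 44}, 1--5, Springer (1992).

\bibitem[BFLS]{BFLS} I.\ Baldom\'a, A.\ Florio, M.\ Leguil and T.\ M-Seara. \emph{Chaoticity of generic analytic convex billiards}, arXiv:2605.19897 (2026).

\bibitem[BDLGT]{BDLGT} M.\ Bessa, G.\ Del Magno, J.\ Lopes Dias, J.\ P.\ Gaiv\~ao and M.\ J.\ Torres. \emph{Billiards in generic convex bodies have positive topological entropy}, Adv.\ Math.\ {\bf 442} (2024).

\bibitem[BJT]{BJT} V.\ Betz, A.\ Joye and S.\ Teufel. \emph{Emergence of exponentially small reflected waves}, arXiv preprint (April 2008).

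\bibitem[BeTe]{BeTe} V.\ Betz and S.\ Teufel. \emph{Precise coupling terms in adiabatic quantum evolution: the generic case}, Commun.\ Math.\ Phys.\ {\bf 260}, 481--509 (2005).

\bibitem[BiMi]{BiMi} M.\ Bialy and A.\ E.\ Mironov. \emph{The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables}, Ann.\ of Math.\ {\bf 196}, 389--413 (2022).

\bibitem[DeRa]{DeRa} A.\ Delshams and R.\ Ram\'irez-Ros. \emph{Poincar\'e--Melnikov--Arnold method for analytic planar maps}, Nonlinearity {\bf 9}, 1--26 (1996).

\bibitem[Ec]{Ec} J.\ \'Ecalle. \emph{Les fonctions r\'esurgentes}, Tome II, Publ.\ Math.\ d'Orsay (1981).

\bibitem[Ge]{Ge} V.\ G.\ Gelfreich. \emph{A proof of the exponentially small transversality of the separatrices for the standard map}, Commun.\ Math.\ Phys.\ {\bf 201}, 155--216 (1999).

\bibitem[Gl]{Gl} A.\ Glutsyuk. \emph{On polynomially integrable Birkhoff billiards on surfaces of constant curvature}, J.\ Eur.\ Math.\ Soc.\ {\bf 23}, 995--1049 (2021).

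\bibitem[KaSo]{KaSo} V.\ Kaloshin and A.\ Sorrentino. \emph{On the local Birkhoff conjecture for convex billiards}, Ann.\ of Math.\ {\bf 188}, 315--380 (2018).

\bibitem[Ka]{Ka} A.\ Katok. \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ.\ Math.\ IH\'ES {\bf 51}, 137--173 (1980).

\bibitem[Ko]{Ko} I.\ Koval. \emph{Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse}, arXiv:2111.12171.

\bibitem[La1]{La1} V.\ F.\ Lazutkin. \emph{The existence of caustics for a billiard problem in a convex domain}, Math.\ USSR Izv.\ {\bf 7}, 185--214 (1973).

\bibitem[La2]{La2} V.\ F.\ Lazutkin. \emph{Splitting of separatrices for the Chirikov standard map}, J.\ Math.\ Sci.\ {\bf 128}, 2687--2705 (2005); Russian original 1984.

\bibitem[MRT1]{MRT1} P.\ Mart\'in, R.\ Ram\'irez-Ros and A.\ Tamarit-Sariol. \emph{On the length and area spectrum of analytic convex domains}, arXiv:1410.1623.

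\bibitem[MRT2]{MRT2} P.\ Mart\'in, R.\ Ram\'irez-Ros and A.\ Tamarit-Sariol. \emph{Exponentially small asymptotic formulas for the length spectrum in some billiard tables}, arXiv:1504.08243.

\bibitem[MaMe]{MaMe} S.\ Marvizi and R.\ Melrose. \emph{Spectral invariants of convex planar regions}, J.\ Differential Geom.\ {\bf 17}, 475--502 (1982).

\bibitem[Mi]{Mi} J.\ Milnor. \emph{Dynamics in One Complex Variable}, 3rd edition, Princeton University Press (2006).

\bibitem[OA]{OA} OpenAI. \emph{Continuous phase foliations create analytic caustic collars} and \emph{Rigidity of smooth billiards with a continuous caustic collar}, preprints, github.com/openai/math (September 2026).

\bibitem[Us]{Us} S.\ Ushiki. \emph{Sur les liaisons-cols des syst\`emes dynamiques analytiques}, C.\ R.\ Acad.\ Sci.\ Paris {\bf 291}, 447--449 (1980).

\bibitem[Vo]{Vo} S.\ M.\ Voronin. \emph{Analytic classification of germs of conformal mappings $(\C,0)\to(\C,0)$ with identity linear part}, Funct.\ Anal.\ Appl.\ {\bf 15}, 1--13 (1981).

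\bibitem[We]{We} M.\ Weinreich. \emph{Algebraic billiards in the Fermat hyperbola}, arXiv:2406.16172.

\end{thebibliography}
\end{document}
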